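\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\Hh}{\mathbf H}
\newcommand{\F}{\mathcal F}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sect}[2]{\bigskip\noindent\S#1\ \textbf{#2}\par\smallskip}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{lem}{Lemma}

\title{Flat analytic functions and the Belgian chocolate problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Call $\delta>0$ admissible if there are stable real polynomials $x,y$ with $\deg x\ge\deg y$ such that $(s^2-2\delta s+1)x+(s^2-1)y$ is stable. Blondel's Belgian chocolate problem asks which $\delta$ are admissible. We prove that they form the interval $0<\delta<\sin\pi\alpha_*$, where $\alpha_*$ is a harmonic measure in an explicit slit domain, and that the endpoint lies between $0.9870$ and $0.9875$. We also find the extremal function of the associated problem on zeros and $1$-points in the disk, and show that it is unique up to the symmetry $z\mapsto-z$. The proof carries the winding number argument for flat optima in $H^\infty$ control over to multivalued maps into the half-plane.
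\end{abstract}

\maketitle

We solve a problem on the stabilization of linear systems which was posed by Blondel [B] in 1994 and has since served as a test case for the design of controllers.

A nonzero real polynomial is \emph{stable} if it has no root with $\Re s\ge0$. A number $\delta>0$ is \emph{admissible} if there are stable $x,y$, with $\deg x\ge\deg y$, for which
\begin{equation}\label{bcp}
(s^2-2\delta s+1)\,x(s)+(s^2-1)\,y(s)
\end{equation}
is stable. In the language of control, the plant $(s^2-1)/(s^2-2\delta s+1)$ is to be stabilized by a stable controller of minimum phase. Blondel offered a kilogram of Belgian chocolate for deciding whether $0.9$ is admissible, and another for finding the range of admissible $\delta$.

The first question was answered affirmatively in [PDV]. Larger admissible values were found by optimization, $0.94375$ in [BHLO] and $0.973974$ in [CS], and Charles and Boston [CB] reached $0.9808348$ by an algebraic method. In the other direction, the admissible values stay away from $1$ (see [B] and [BRS]), and Bergweiler and Eremenko [BE] obtained the upper bound $0.999579$. These are the best bounds known to us.

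The upper bounds come from function theory. Let $\Delta$ be the open unit disk, $\Gamma$ its boundary, $\Hh$ the upper half-plane and $\Delta^+=\Delta\cap\Hh$. A function is \emph{real} if $f(\bar z)=\overline{f(z)}$. For $0<t<1$, let $\F_t$ be the set of real analytic functions on $\Delta$ whose only zero is a simple one at $0$ and whose only $1$-points are simple ones at $\pm it$. As explained in [BE], Blondel's problem comes down to finding the least $t$ for which $\F_t\ne\emptyset$, the parameters being related by
\begin{equation}\label{dt}
\delta=\frac{1-t^2}{1+t^2}.
\end{equation}

The answer is as follows. For $h>0$, remove from $\Delta$ the images under $q=e^{\pi i\tau}$ of the half-disk $\{\tau\in\Hh:|\tau+\frac12|\le\frac12\}$ and of the segment $(0,ih]$. What remains is a simply connected domain $D_h$ containing $0$. Let $\alpha(h)$ be the harmonic measure at $0$ of the image of the semicircle, and $\beta(h)$ that of the slit, both sides included. There is exactly one $h_*$ with $\alpha(h_*)=\beta(h_*)$. Put
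\begin{equation}\label{answer}
\alpha_*=\alpha(h_*),\qquad \delta_*=\sin\pi\alpha_* .
\end{equation}
We shall prove (in Theorem 4) that $\delta$ is admissible if and only if $\delta<\delta_*$, and (in Theorem 2) that $0.9870<\delta_*<0.9875$. The extremal problem for $\F_t$ is solved in Theorem 3.

The method comes from Whittlesey's work [W] on $H^\infty$ control with a hypoconvex constraint. There one moves through a family of \emph{flat} functions, whose boundary values lie on the edge of the constraint, until the interpolation condition is met. Optimality and uniqueness are then proved without convexity. The difference between the flat function and a competitor is paired with a conormal to the constraint, the constraint is pushed slightly outward, and a winding number shows that the pairing cannot have the zeros which interpolation forces on it [W, Lemma 4]. For scalar functions, tests by flatness and winding number go back to Helton [He]; see also [HMa]. Our constraint set $\C\setminus\{0,1\}$ is not simply connected, so the theorems of those papers do not apply. We show (in Theorem 1) that the argument survives on the universal cover, once the pairing is made invariant under $PSL_2(\R)$.

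We also owe two things to [BE]. One is the use of the Schwarz lemma to restrict the monodromy. The other is the limit $h=\infty$ of our family, which is a covering map studied there. Our extremal function has a critical point, so it is not a covering map, and the Schwarz lemma does not prove it extremal.

The following notation is fixed throughout. Let $\Lambda=1-\lambda$, where $\lambda$ is the elliptic modular function. Then $\Lambda:\Hh\to\C\setminus\{0,1\}$ is a universal covering, whose group $G$ consists of the elements of $PSL_2(\mathbf Z)$ congruent to the identity modulo $2$. We have $\Lambda(\tau)=L(e^{\pi i\tau})$, where $L(q)=1-16q+\cdots$ is analytic and locally injective on $\Delta$, omits $0$, equals $1$ only at $0$, and has no meromorphic continuation across any point of $\Gamma$. Let $C_0$ be the positive imaginary axis and $C_1$ the semicircle over $(-1,0)$. Then $\Lambda(C_0)=(0,1)$ and $\Lambda(C_1)=(-\infty,0)$, and $\Lambda$ maps the ideal triangle $T$ with vertices $-1,0,\infty$ conformally onto $\Hh$. Hyperbolic metrics have curvature $-1$. Finally,
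\[
\kappa=\frac{\log(3+2\sqrt2)}{\pi}=0.561099\ldots,\qquad \nu=\frac{1-\kappa^2}{2}=0.342583\ldots.
\]

\sect{1}{A uniqueness theorem.}

Let $f$ be analytic on $\Delta$, with $P=f^{-1}(\{0,1\})$ finite. A \emph{lift} of $f$ is a multivalued analytic function $\tau:\Delta\setminus P\to\Hh$ with $\Lambda\circ\tau=f$. Continuation along loops defines a homomorphism $\pi_1(\Delta\setminus P)\to G$. Two functions with the same set $P$ \emph{have the same monodromy} if they have lifts defining the same homomorphism.

We call $f$ \emph{flat} if, on some annulus $r<|z|<1$, a branch of $\tau$ followed by an element of $PSL_2(\R)$ gives a function $W$ with two properties: continuation around the annulus multiplies $W$ by a positive constant, and the single-valued function $\arg W\in(0,\pi)$ tends to $0$ as $|z|\to1$. Thus the boundary values of the lift lie on the edge of $\Hh$.

\begin{theorem}
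Let $f$ and $g$ be analytic on $\Delta$. Suppose that $f^{-1}(\{0,1\})=g^{-1}(\{0,1\})=P$ consists of $N$ points, and that $f$ and $g$ have the same monodromy. If $f$ is flat and $f'$ has at most $N-2$ zeros in $\Delta\setminus P$, counted with multiplicity, then $g=f$.
\end{theorem}

\begin{proof}
Let $\tau,\sigma$ be lifts of $f,g$ defining the same homomorphism, and suppose $\sigma\not\equiv\tau$. Put
\begin{equation}\label{psi}
\Psi=(\sigma-\tau)\cdot\frac{\bar\sigma-\tau}{\Im\sigma}\cdot\frac1{\tau'} .
\end{equation}
If we apply $\tau\mapsto(a\tau+b)/(c\tau+d)$ in $PSL_2(\R)$ to both lifts, then $(\sigma-\tau)(\bar\sigma-\tau)$ and $\tau'\Im\sigma$ are both divided by $|c\sigma+d|^2(c\tau+d)^2$. Hence $\Psi$ is single-valued, and it may be computed in any normalization of the pair $(\tau,\sigma)$. The middle factor of \eqref{psi} always lies in the open lower half-plane. We estimate the winding number of $\Psi$ on $|z|=r$ in two ways, taking $r$ close to $1$ and such that $\sigma\ne\tau$ on this circle.

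First we add the local indices. In $\Delta\setminus P$, the index of $\Psi$ at a point is the order of vanishing of $\sigma-\tau$ minus that of $f'$. At $p\in P$ the local monodromy is parabolic, and we normalize it to be translation by $\pm1$. Then $e^{2\pi i\tau}$ and $e^{2\pi i\sigma}$ are single-valued and bounded near $p$, with winding number $\pm1$. So the sign is plus, and each lift has the form $(2\pi i)^{-1}\log(z-p)$ plus a function analytic at $p$. Therefore $\sigma-\tau$ is analytic at $p$, the function $1/\tau'$ has a simple zero there, and the index of $\Psi$ at $p$ is at least $1$. The winding number of $\Psi$ on $|z|=r$ is thus at least $N-(N-2)=2$.

Next we use the normalization in the definition of flatness, so that $\tau=W$ near $\Gamma$. With principal logarithms, $\psi=\log\sigma-\log\tau$ is single-valued there, $|\Im\psi|<\pi$, and
\[
\Psi=\psi\cdot\frac{e^\psi-1}{\psi}\cdot\frac{\bar\sigma-\tau}{\Im\sigma}\cdot\frac{\tau}{\tau'} .
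\]
All four factors are single-valued. The second has winding number $0$, because $(e^\psi-1)/\psi$ has a logarithm on the strip $|\Im\psi|<\pi$, and so has the third. The positive harmonic function $\arg\tau$ vanishes on $\Gamma$. By reflection and the Hopf lemma, $z\tau'/\tau$ extends across $\Gamma$, where it is purely imaginary and nonzero. So the fourth factor has winding number $1$.

For the first factor, note that $\Im\psi>-\arg\tau$. Given $\epsilon>0$, the function $\psi+i\epsilon$ therefore takes values in $\Hh$ on circles close enough to $\Gamma$, and has winding number $0$ on them. By the argument principle in an annulus, its winding number on $|z|=r$ is at most $0$. For small $\epsilon$ this is also the winding number of $\psi$. Thus $\Psi$ has winding number at most $1$, a contradiction.
\end{proof}

\sect{2}{A family of flat functions.}

The boundary of $D_h$, positively oriented, has three parts. In the variable $\tau$ they are the semicircle $C_1$ from $-1$ to $0$, the slit from $0$ up to $ih$ and down again, and the segment $[0,1]$. Let $\phi_h:\Delta^+\to D_h$ be the conformal map under which they correspond to $(-1,0)$, $(0,1)$ and the upper half of $\Gamma$. Put $z_h=\phi_h^{-1}(0)$ and $f_h=L\circ\phi_h$.

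\begin{lemma}
The function $f_h$ extends to a real analytic function on $\Delta$. Its only zero is $0$, with $f_h'(0)>0$. Its only $1$-points are simple ones at $z_h$ and $\bar z_h$. It is flat, $f_h'$ has exactly one zero, which is simple, and $f_h$ has no meromorphic continuation across $\Gamma$.
\end{lemma}

\begin{proof}
The boundary values of $f_h$ are negative on $(-1,0)$ and lie in $(0,1)$ on $(0,1)$. As $z\to0$ in $\Delta^+$, the point $\tau$ tends to $0$ inside $T$, so $f_h\to0$ with $\Im f_h>0$. The reflection principle gives the extension, and $f_h'(0)>0$. The statements on zeros and $1$-points follow from the properties of $L$. The map $\phi_h$ continues conformally across $(-1,0)$, $(0,1)$ and the upper half of $\Gamma$, except at the preimage of the tip of the slit, where it doubles angles. This gives the statements on $f_h'$ and on continuation.

Near the upper half of $\Gamma$, take the branch of $\tau$ which maps that arc onto $[0,1]$. It maps real points near $1$ into $C_0$ and real points near $-1$ into $C_1+2$. Put
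\begin{equation}\label{u}
W=\frac{\sqrt2+\tau}{\sqrt2-\tau},\qquad u=\exp\Big(\frac i\kappa\log W\Big).
\end{equation}
Then $W$ takes $[0,1]$ to $[1,e^{\pi\kappa}]$, $C_0$ into $|W|=1$, and $C_1+2$ into $|W|=e^{\pi\kappa}$. So $u$ is real at real points. It extends by reflection to a conformal map of a neighborhood of $\Gamma$ which preserves $\Gamma$. Since $W=u^{-i\kappa}$, the function $f_h$ is flat.
\end{proof}

The harmonic measures $\alpha$ and $\beta$ are continuous in $h$. By the maximum principle, $\alpha$ and $1-\alpha-\beta$ are strictly decreasing, so $\beta$ is strictly increasing. As $h\to0$ we have $\beta\to0$, and as $h\to\infty$ the slit approaches $0$ and $\beta\to1$. Hence $\beta-\alpha$ has exactly one zero $h_*$.

In $\Delta^+$, the harmonic measure of $(0,1)$ minus that of $(-1,0)$ has the sign of $\Re z$. Therefore
\begin{equation}\label{sign}
\Re z_h\ \text{ has the sign of }\ h-h_* .
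\end{equation}
In particular $z_{h_*}=it_*$ for some $t_*\in(0,1)$, and $f_*=f_{h_*}$ belongs to $\F_{t_*}$. The harmonic measure of the upper half of $\Gamma$ at $it$ is $\frac4\pi\arctan t$. Thus $2\arctan t_*=\frac\pi2-\pi\alpha_*$, so $t_*$ and the number $\delta_*$ of \eqref{answer} are related by \eqref{dt}.

\sect{3}{The motion of the zero and the $1$-points.}

To locate $t_*$ we follow the family from $h=\infty$. Let $q_0=e^{-\pi h}$ be the tip of the slit. The construction of \S2 also makes sense for $q_0=0$, where it gives a function with a double $1$-point.

Sew the exterior of the unit circle in the $u$-sphere to $\Delta$ by means of \eqref{u}. The result is a sphere, on which we take the coordinate $w$ with $w=u+O(1/u)$ at infinity. This coordinate is real on the real axis. Let $\Omega$ be the domain corresponding to $\Delta$, and let $w_0,w_+,w_-,c$ correspond to $0,z_h,\bar z_h$ and the critical point. The formula $W=u^{-i\kappa}$ continues $\tau$ to a multivalued meromorphic function on $\C\setminus\{w_0,w_\pm\}$. Its only critical point is $c$, and its monodromy does not depend on $h$. Write $v_j=w_j-c$ for $j\in\{0,+,-\}$.

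The equations in the next lemma are of classical type. The first is Loewner's equation, and the second is an equation of isomonodromic deformation, of the kind that leads to the sixth Painlev\'e equation.

\begin{lemma}
There is an analytic parameter $\theta=\theta(q_0)$ on $0\le q_0<1$, with $\theta(0)=0$ and $\theta'>0$, such that the points $w_j$, and also the point of $\partial\Omega$ with a fixed value of $u$, move according to
\begin{equation}\label{loew}
\dot w=-\frac1{w-c}
\end{equation}
for $\theta>0$, while
\begin{equation}\label{cc}
\ddot c=-\sum v_j^{-3}+\frac12\Big(\sum v_j^{-1}\Big)\Big(\dot c^{\,2}+\sum v_j^{-2}\Big)+\frac{\dot c\sum v_j+1-\nu}{v_0v_+v_-}.
\end{equation}
The functions $w_0$, $c$, $v_+v_-$ and $(v_++v_-)/(v_+v_-)$ are analytic in $\theta$, including at $\theta=0$.
\end{lemma}

\begin{proof}
Near $c$ our sphere is the two-sheeted surface of $\xi=\sqrt{q-q_0}$. When $q_0$ varies a little, only this two-sheeted disk changes, and it remains attached to the rest of the sphere by the function $q$. The attaching map is analytic in $q_0$, which may be taken complex here. By the analytic dependence of uniformization on parameters [AB], $w$ is jointly analytic in $q_0$ and the local coordinates. This holds at $q_0=0$ too. The points $w_\pm$ are given by $\xi=\pm i\sqrt{q_0}$. So $v_++v_-$ and $v_+v_-$ are analytic in $q_0$ and vanish at $0$, the latter to exactly first order.

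The function $V=(\partial\tau/\partial q_0)/(\partial\tau/\partial w)$ is single-valued, since the monodromy is constant. It is regular at $w_j$, with value $-dw_j/dq_0$, and it is $O(1/w)$ at infinity. Its only pole is at $c$, where $q=q_0+K(w-c)^2+\cdots$ with $K>0$. So $V=1/(2K(w-c))$. Put $d\theta=dq_0/(2K)$ and redefine $V=1/(w-c)$. Then $\dot\tau=V\tau'$, which gives \eqref{loew}.

The Schwarzian derivative of $\tau$ is a rational function
\[
Q=\sum\Big(\frac1{2(w-w_j)^2}+\frac{\gamma_j}{w-w_j}\Big)-\frac3{2(w-c)^2}+\frac{\gamma}{w-c},
\]
and $Q=(1-\nu)w^{-2}+O(w^{-4})$ at infinity. Hence $\sum\gamma_j=-\gamma$ and $\sum\gamma_jv_j=1-\nu$. From $\dot\tau=V\tau'$ we get $\dot Q=V'''+2V'Q+VQ'$. Comparing principal parts at $c$ gives
\[
\dot c=\gamma,\qquad \sum\gamma_jv_j^{-1}=\tfrac12\Big(\gamma^2+\sum v_j^{-2}\Big),\qquad \dot\gamma=\sum\big(\gamma_jv_j^{-2}-v_j^{-3}\big).
\]
Now \eqref{cc} follows from the identity $v_j^{-2}=v_j^{-1}\sum_iv_i^{-1}+(v_j-\sum_iv_i)/(v_0v_+v_-)$.
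\end{proof}

\begin{lemma}
At $\theta=0$ we have $w_0=-d/2$ and $w_\pm=c=d/2$, where $0.05057<d<0.05059$. Moreover $|w-u|<0.0003$ on $\partial\Omega$.
\end{lemma}

\begin{proof}
Here $\tau$ maps the upper half of $\Omega$ conformally onto
\[
\{\tau\in\Hh:0<\Re\tau<2,\ |\tau-\tfrac32|>\tfrac12\}.
\]
The set $\{\tau\in\Hh:\arg W<3\pi/4\}$ lies in the disk $|\tau-i\sqrt2|<2$, hence in $\Re\tau<2$. So $w(u)$ is univalent for $|u|>r_0=e^{-3\pi/(4\kappa)}$, and omits $w_0$ and $c$ there. We have $r_0<0.0151$. The area theorem gives $|w-u|\le r_0^2/(1-r_0)<0.0003$ for $|u|=1$, and also $d=c-w_0\le4r_0<0.061$.

The Schwarzian is now
\[
Q=\frac1{2(w-w_0)^2}+\frac1{2(w-c)^2}-\frac{\nu}{(w-w_0)(w-c)},
\]
and the absence of a term in $w^{-3}$ gives $w_0+c=0$. The upper half of the core circle of $d/2<|w|<0.99$ is mapped by $\tau$ to a curve from $C_0$ to $C_1+2$. These geodesics are at distance $\pi\kappa$. So $\pi\kappa\le\pi^2/\log(1.98/d)$ by the Schwarz lemma, and $d>0.007$.

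By the form of $Q$, the function $\tau$ is a quotient of solutions of a hypergeometric equation. The solution which is analytic at $w_0$ is $F(a,\bar a;1;(w-w_0)/d)$, with $a=(1+i\kappa)/2$. As $w$ decreases from $w_0$, the point $\tau$ starts at $0$ and runs repeatedly around the circle containing $C_1$, and this solution vanishes exactly when $\tau$ returns to $0$. By \eqref{u} this happens at $u=-e^{(2j+1)\pi/\kappa}$, $j\ge0$. By Gauss's connection formula, as $w\to-\infty$ the solution is a constant times
\[
|w|^{-1/2}\Big(\cos\Big(\frac\kappa2\log\frac{|w|}d+\varphi\Big)+o(1)\Big),\qquad \varphi=\arg\frac{\mathit\Gamma(i\kappa)}{\mathit\Gamma(a)^2},
\]
where $\mathit\Gamma$ is Euler's function. Hence $\log d\equiv2\varphi/\kappa$ modulo $2\pi/\kappa$. The bounds $0.007<d<0.061$ leave only one value. By the Taylor series of $\log\mathit\Gamma$ it is
\[
\log d=\log16-\frac\pi\kappa+2\sum_{j\ge1}(-1)^j(1-4^{-j})\frac{\zeta(2j+1)}{2j+1}\kappa^{2j}=-2.98419\ldots.\qedhere
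\]
\end{proof}

\begin{theorem}
We have $0.0794<t_*<0.0808$, and consequently $0.9870<\delta_*<0.9875$.
\end{theorem}

\begin{proof}
From now on we measure $w$ in units of $d$ and $\theta$ in units of $d^2$. This does not change \eqref{loew} and \eqref{cc}. Put
\[
b=-\frac1{v_0},\quad m=v_+v_-,\quad k=-\frac{v_++v_-}{m},\quad a=b-\dot c,\quad l=b-a-k .
\]
Then \eqref{loew} and \eqref{cc} become
\begin{equation}\label{sys}
\begin{aligned}
\dot b&=b^2a, & m\dot k&=2b-2a-3k-mk^2l,\\
\dot m&=2+mkl,\quad & m\dot a&=a+2k-(1+\nu)b+\tfrac12m\big(k^2(b-k)+(b+k)a^2\big).
\end{aligned}
\end{equation}
At $\theta=0$ we have $b=1$ and $m=0$, and then \eqref{sys} forces $k=2\nu$ and $a=1-3\nu$. Write $w_+-w_0=X+i\eta$ and $Y=c-\Re w_+$. By \eqref{loew},
\begin{equation}\label{int}
w_0=-\tfrac12+\int_0^\theta b,\quad X=1+\int_0^\theta\big(\tfrac k2-b\big),\quad Y=\int_0^\theta\big(b-a-\tfrac k2\big),\quad \eta^2=m-Y^2 .
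\end{equation}
In \S5 we show that the power series solution of \eqref{sys} converges for $|\theta|\le\frac32$, that $w_0,\Re w_+,c,\eta$ increase and $X$ decreases on $[0,\frac32]$, and that
\begin{equation}\label{num}
\begin{gathered}
0.0079<X(1.474)<0.009,\qquad 0.003<X(1.48)<0.0043,\\
0.954<w_0<0.961,\quad 2.491<\eta^2<2.506,\quad c<2\qquad(1.474\le\theta\le1.48).
\end{gathered}
\end{equation}
By Lemma 2, this solution describes our family at every $\theta\le1.48$ which the family attains. Fix such a $\theta>0$.

By \eqref{loew}, as long as $d|w|>0.995$ on $\partial\Omega$, the points $dw$ with $w\in\partial\Omega$ have moved by at most $1.48d^2/(0.995-2d)<0.0043$. With Lemma 3 this gives
\[
\big|\,d|w|-1\big|<0.0046\qquad\text{on }\partial\Omega .
\]
Let $z(w)$ be the original coordinate, which maps $\Omega$ onto $\Delta$, and write
\[
z(w)=E(w)e^{\chi(w)},\qquad E(w)=\frac{d(w-w_0)}{1-d^2w_0w},
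\]
with $\chi$ analytic on $\Omega$ and real on the real axis. Since $d|w_0|<0.05$ and
\[
|E|^2-1=\frac{(d^2|w|^2-1)(1-d^2w_0^2)}{|1-d^2w_0w|^2},
\]
we have $|\Re\chi|<0.0053$ on $\partial\Omega$, hence on $\Omega$. The segment from $\Re w_+$ to $w_+$ is at distance at least $0.9/d$ from $\partial\Omega$. So the gradient estimate for bounded harmonic functions gives
\[
|\Im\chi(w_+)|\le\frac4\pi\cdot\frac{0.0053}{0.9}\,d\eta<0.0007 .
\]
On the other hand,
\[
\cot\arg E(w_+)=\frac1\eta\Big(X-\frac{d^2w_0(X^2+\eta^2)}{1-d^2w_0^2}\Big).
\]
By \eqref{num} and monotonicity, the expression in parentheses exceeds $0.997X-0.0062>0.0016$ for $\theta\le1.474$, and it is less than $0.0043-0.006$ for $\theta=1.48$. The cotangent is greater than $0.001$ in the first case and less than $-0.001$ in the second. Hence $\Re z_h>0$ in the first case and $\Re z_h<0$ in the second.

By \eqref{sign}, the value of $\theta$ belonging to $h_*$ therefore lies between $1.474$ and $1.48$. There \eqref{num} gives $0.0799<|E(w_+)|<0.0803$. Since $t_*=|E(w_+)|e^{\Re\chi(w_+)}$, the theorem follows.
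\end{proof}

\noindent\emph{Remark.} Neglecting $\chi$ in this computation gives $t_*\approx0.08014$ and $\delta_*\approx0.98724$. We do not claim to have proved these further digits.

\sect{4}{The stabilization problem.}

Theorem 1 compares only functions with the same monodromy. For small $t$ this is no restriction.

\begin{lemma}
If $t\le\frac18$, all functions $f\in\F_t$ with $f'(0)>0$ have the same monodromy.
\end{lemma}

\begin{proof}
Such an $f$ is negative on $(-1,0)$ and has values in $(0,1)$ on $(0,1)$. On the simply connected domain $\Delta^+\setminus[it,i)$, choose the lift $\sigma$ which takes the points near $0$ into $T$. It maps $(0,1)$ into $C_0$ and $(-1,0)$ into $C_1$, and it continues across these intervals by reflection in $C_0$ and $C_1$. The monodromy is therefore determined by the element $M\in G$ belonging to a positive loop around $it$.

Since the $1$-point is simple, $M$ is conjugate in $G$ to $\tau\mapsto\tau+2$. Thus
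\[
M=\begin{pmatrix}1-2pn&2p^2\\-2n^2&1+2pn\end{pmatrix},\qquad p\text{ odd},\quad n\text{ even},\quad \gcd(p,n)=1 .
\]
It suffices to show that $n=0$. The geodesic $MC_1$ has endpoints $y_1=M(0)$ and $y_2=M(-1)$, and
\[
\cosh\operatorname{dist}(C_0,MC_1)=\Big|\frac{y_1+y_2}{y_1-y_2}\Big|=\big|4p^2\big(1+2n(p+n)\big)-1\big| .
\]
Suppose $n\ne0$. Then $n(p+n)$ is a nonzero even integer. If $|p|=1$ it is positive, and the right side is at least $19$. If $|p|\ge3$, the right side is at least $107$. In either case the distance exceeds $3.6$.

The function $z=\frac t2(\omega-1/\omega)$ maps the annulus $1<|\omega|<15.9$ into $\Delta\setminus[-it,it]$. The upper half of the core circle goes to a curve from $(0,1)$ to $(-1,0)$ which crosses $[it,i)$ once. Continuing $\sigma$ along it, we obtain a curve from $C_0$ to $MC_1$. By the Schwarz lemma its length is at most $\pi^2/\log15.9<3.6$. Hence $n=0$.
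\end{proof}

\begin{theorem}
The class $\F_t$ is nonempty if and only if $t\ge t_*$. The class $\F_{t_*}$ consists of the two functions $f_*(z)$ and $f_*(-z)$.
\end{theorem}

\begin{proof}
Let $g\in\F_{t_*}$. Replacing $g(z)$ by $g(-z)$ if necessary, assume $g'(0)>0$. Since $t_*<\frac18$ by Theorem 2, Lemma 4 shows that $g$ and $f_*$ have the same monodromy. By Lemma 1, Theorem 1 applies with $N=3$, and $g=f_*$.

If $t<t_*$ and $f\in\F_t$, then $f(tz/t_*)$ belongs to $\F_{t_*}$ and continues across $\Gamma$, contrary to Lemma 1. If $t\ge t_*$, then $f_*(t_*z/t)$ belongs to $\F_t$.
\end{proof}

The passage back to polynomials is well known (see [B], [BE]). We include it in order to settle the endpoint and the condition on degrees.

\begin{theorem}
A number $\delta>0$ is admissible if and only if $\delta<\delta_*=\sin\pi\alpha_*$.
\end{theorem}

\begin{proof}
Suppose $\delta$ is admissible, and let $f$ be the quotient of $(s^2-1)y$ by \eqref{bcp}. In $\Re s>0$ this rational function has no pole, its only zero is a simple one at $1$, and its $1$-points are the roots of $s^2-2\delta s+1$. We cannot have $\delta=1$, since then \eqref{bcp} vanishes at $1$. Nor can we have $\delta>1$, since then $f$ would equal $1$ at positive points on both sides of its only change of sign. So $\delta<1$. Define $t$ by \eqref{dt}. In the variable $z=(s-1)/(s+1)$, the function $f$ is a rational member of $\F_t$. As $f_*$ is not rational, Theorem 3 gives $t>t_*$, that is, $\delta<\delta_*$.

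Conversely, let $0<\delta<\delta_*$, so that $t>t_*$. Write
\[
f_*(t_*z/t)=-z^2/t^2+z(z^2+t^2)H(z),
\]
where $H$ is real and analytic near $\overline\Delta$. Replace $H$ by a Taylor polynomial of high degree. By Rouch\'e's theorem we obtain a real polynomial $A$, of degree $n$ say, whose only zero in $\overline\Delta$ is a simple one at $0$ and whose only $1$-points there are simple ones at $\pm it$. Define $x$ and $y$ by
\[
(s^2-1)y=(s+1)^{n+1}A\Big(\frac{s-1}{s+1}\Big),\qquad (s^2-2\delta s+1)x=(s+1)^{n+1}-(s^2-1)y .
\]
These are stable polynomials. Both have degree $n-1$, because $A(1)\ne0,1$. The polynomial \eqref{bcp} is $(s+1)^{n+1}$, which is stable.
\end{proof}

\sect{5}{Appendix.}

It remains to justify the estimates used in Theorem 2.

\begin{lem}
The system \eqref{sys} has a unique formal power series solution with $b(0)=1$ and $m(0)=0$. It converges for $|\theta|\le\frac32$, and the functions \eqref{int} satisfy \eqref{num} and the monotonicity statements preceding it.
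\end{lem}

\begin{proof}
Write the system as
\begin{equation}\label{fix}
\theta\dot b=\theta b^2a,\quad \theta\dot m=2\theta+\theta mkl,\quad 2\theta\dot k+3k+2a=R,\quad 2\theta\dot a-a-2k=S,
\end{equation}
where
\begin{align*}
R&=2b-mk^2l-(m-2\theta)\dot k,\\
S&=-(1+\nu)b+\tfrac12m\big(k^2(b-k)+(b+k)a^2\big)-(m-2\theta)\dot a .
\end{align*}
Let a subscript $j$ denote the coefficient of $\theta^j$. The first two equations give $b_j$ and $m_j$ from coefficients of lower order. These in turn determine $R_j$ and $S_j$, and then
\begin{equation}\label{rec}
k_j=\frac{(2j-1)R_j-2S_j}{(2j+1)^2},\qquad a_j=\frac{(2j+3)S_j+2R_j}{(2j+1)^2}.
\end{equation}
To six decimals, the first coefficients are
\[
\begin{array}{c|rrrr}
j&b_j&a_j&k_j&m_{j+1}\\ \hline
0&1&-0.027750&0.685167&2\\
1&-0.027750&0.019718&-0.083318&0.234727\\
2&0.010629&0.000118&0.006771&0.015712\\
3&-0.000529&0.000001&-0.000741&0.001636\\
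4&0.000119&0.000000&0.000089&0.000082
\end{array}
\]
We call the later terms of each series its \emph{tail}. We use the submultiplicative norm $\|F\|=\sum|F_j|(3/2)^j$. Substitute the four Taylor polynomials of the table into the right sides of \eqref{fix} and multiply out. The terms of degree at least $5$ (at least $6$ in the second equation) have norms less than
\[
0.0005,\qquad 0.001,\qquad 0.0012,\qquad 0.0003,
\]
respectively.

We claim that the sums $\sum j|F_j|(3/2)^j$ over the tails of $F=b,m,k,a$ are at most
\begin{equation}\label{tails}
0.002,\qquad 0.012,\qquad 0.005,\qquad 0.003,
\end{equation}
respectively. The norms of the tails are then at most
\[
\epsilon_b=0.0004,\qquad\epsilon_m=0.002,\qquad\epsilon_k=0.001,\qquad\epsilon_a=0.0006 .
\]
We prove \eqref{tails} for partial sums, by induction in the order in which the coefficients are determined. For any tails satisfying \eqref{tails}, the table gives
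\begin{gather*}
\|b\|\le1.07,\quad\|a\|\le0.06,\quad\|k\|\le0.83,\quad\|m\|\le3.6,\quad\|m-2\theta\|\le0.6,\\
\|\dot k\|\le0.12,\qquad\|\dot a\|\le0.03,\qquad\|l\|,\ \|b-k\|\le0.41,\\
\|l-k\|,\ \|2l-k\|,\ \|2b-3k\|\le0.54 .
\end{gather*}
Apply the mean value inequality to the right sides of \eqref{fix}. Their terms of the degrees just named, up to the order being determined, have norms at most
\begin{align*}
0.0005+1.5(0.13\epsilon_b+1.15\epsilon_a)&<0.002,\\
0.001+1.5\big(0.35\epsilon_m+3.6(0.83(\epsilon_b+\epsilon_a)+0.54\epsilon_k)\big)&<0.012,\\
0.0012+2\epsilon_b+0.41\epsilon_m+3.6\big(0.69(\epsilon_b+\epsilon_a)+0.45\epsilon_k\big)+0.4\cdot0.005&<0.009,\\
0.0003+1.35\epsilon_b+0.18\epsilon_m+1.8(0.7\epsilon_b+0.46\epsilon_k+0.23\epsilon_a)+0.4\cdot0.003&<0.004 .
\end{align*}
The first two lines give \eqref{tails} for $b$ and $m$. For $j\ge5$, \eqref{rec} implies
\[
j|k_j|\le0.5|R_j|+0.083|S_j|,\qquad j|a_j|\le0.54|S_j|+0.083|R_j| ,
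\]
so the last two lines give \eqref{tails} for $k$ and $a$. This proves the claim, and with it the convergence.

On $[0,\frac32]$ we now have $b>0.93$, $|a|\le0.06$ and $0<k\le0.83$, and $m>0$ for $\theta>0$. Also $\eta^2=2\theta+O(\theta^2)$, and \eqref{sys} gives $Y=km/2$ and $(\eta^2)^{\textstyle\cdot}=2\eta^2/m$. The monotonicity statements follow.

Finally, if the tails are omitted in \eqref{int}, the errors in $w_0$, $X$, $Y$ and $\eta^2$ for $\theta\le1.48$ are at most $0.0001$, $0.00023$, $0.00038$ and $0.0028$. The values so obtained are
\[
\begin{array}{c|cccc}
\theta&w_0&X&Y&\eta^2\\ \hline
1.474&0.9547&0.00821&1.01115&2.4942\\
1.480&0.9606&0.00405&1.01530&2.5027
\end{array}
\]
Since $c=w_0+X+Y$, this proves \eqref{num}.
\end{proof}

\end{document}
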